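\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conditionA}{A\kern-0.1mm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathscr G}
\newcommand{\HH}{\mathscr H}
\newcommand{\LL}{\mathcal L}
\newcommand{\N}{\mathrm N}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ee}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The threshold for absolute continuity]
{The sharp threshold for absolute continuity of the invariant measure of random matrix products on the projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
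Consider the products $G_n=g_n\cdots g_1$ of independent matrices with common law $\mu$ on $\SL(V)$, where $V=\R^d$ and $d\geq3$. Assume that the support of $\mu$ is finite and generates a Zariski dense semigroup. Let $h$ be the entropy of the walk, $\lambda_1$ its first Lyapunov exponent and $\nu$ its invariant measure on the projective space. We prove that $\nu$ is absolutely continuous if $h>d\lambda_1$. This is sharp, since $\nu$ is singular if $h<d\lambda_1$. Above the threshold, the density has fractional Sobolev regularity and the transfer operator has a spectral gap on $L^q$ for some $q>1$. No arithmetic or separation hypothesis is made, and the group generated by $\mu$ may be discrete. On the way we compute the Furstenberg entropy of every partial flag variety: it is the minimum of $h$ and the rate of volume contraction.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main objectives}
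The theory of products of random matrices, founded by Furstenberg and Kesten \cite{FK60,Fur63}, is largely built on one probability measure. Let $(g_n)_{n\geq1}$ be independent elements of $\SL(V)$, $V=\R^d$, with law $\mu$, and put $G_n=g_n\cdots g_1$. Under the usual algebraic conditions, the Markov chain $G_n\cdot x$ on the projective space $\PP(V)$ has a unique invariant probability measure $\nu$. The regularity of $\nu$ governs the coefficients $\langle f,G_nv\rangle$. Guivarc'h \cite{Gui90} proved that $\nu$ is H\"older regular near hyperplanes. Xiao, Grama and Liu \cite{XGL21} derived a family of limit theorems for the coefficients from several forms of this property, and P\'eneau \cite{Pen24} obtained regularity under optimal moment assumptions. These estimates leave open the basic question of when $\nu$ has a density.

For finitely supported $\mu$, Kaimanovich and Le Prince \cite{KL11} conjectured that the invariant measure on complete flags is always singular. Counterexamples were given by B\'ar\'any, Pollicott and Simon \cite{BPS12} and Bourgain \cite{Bou12} for $d=2$, and by Benoist and Quint \cite{BQ18} in higher dimension; see also \cite{Leq22,Kog22}. Kittle \cite{Kit23} proved absolute continuity for $d=2$ when the ratio of entropy to Lyapunov exponent is large in terms of a separation rate. These results concern special families, or walks whose exponents are very small compared with their entropy.

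A count of volumes shows where the transition should be. Let $h$ be the entropy of the walk and $\lambda_1>\dots>\lambda_d$ its Lyapunov exponents. The product $G_n$ takes about $e^{nh}$ typical values, and each of them sends most of $\PP(V)$ into a set of volume about $e^{-nd\lambda_1}$. So $\nu$ is singular when $h<d\lambda_1$. Our first objective is the converse: for $d\geq3$ and every finitely supported Zariski dense $\mu$,
\begin{equation}\label{intro1}
h>d\lambda_1\quad\Longrightarrow\quad \nu\text{ has a density in $L^q$ for some $q>1$.}
\end{equation}
Nothing is assumed about the entries of the matrices. When $d\lambda_1<h<\sum_{p<q}(\lambda_p-\lambda_q)$, the invariant measure on complete flags is singular, and the walk may live on a discrete group. In this range the density of $\nu$ is not explained by equidistribution in the group, which is the mechanism of \cite{Bou12,Leq22,Kog22}.

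Our second objective, which is the main step towards the first, is the formula
\begin{equation}\label{intro2}
h_S=\min\{h,\Lambda_S\}
\end{equation}
for the Furstenberg entropy $h_S$ of any partial flag variety, where $\Lambda_S$ is the rate of volume contraction. The upper bound is known \cite{Led85,LL23}. For complete flags, equality was proved by Ledrappier \cite{Led85} for discrete groups, and by Hochman and Solomyak \cite{HS17} for $d=2$ under exponential separation. Li, Pan and Xu \cite{LPX23} computed the dimension of $\nu$ for $d=3$ under the same kind of hypothesis. For self-affine measures in any dimension, see \cite{LPZ26}. For self-similar measures on the line, separation was recently removed by OpenAI \cite{OAI26} and by Kittle and Kogler \cite{KK26}.

\subsection{Proof strategy}
The starting point is that a rapidly oscillating density carries more information than a point of $\PP(V)$: it also has a direction of oscillation. The walk pushes this direction towards the conormal of the Oseledets hyperplane. Images of the density under words with different hyperplanes are therefore almost orthogonal, even when their supports overlap. In Section \ref{S6} we show in this way that high frequencies are damped once the Furstenberg entropy of $\PP(V)$ equals $d\lambda_1$ and that of the pairs (line, hyperplane) is larger. This is an entropy form of Tsujii's transversality method \cite{Tsu01}. Both hypotheses follow from \eqref{intro2}.

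Section \ref{S4} proves \eqref{intro2} for complete flags. As in \cite{HS17}, an excess of entropy produces clusters of nearby products which the limit flag cannot tell apart. Conjugation by the next block of the walk randomizes their relative displacements. If the invariant measure is sparse, this makes them distinguishable, however close they are.

Section \ref{S5} passes to partial flags. If a partial flag does not determine the complete one, then two trajectories with the same partial flag give two coordinates on a common leaf. These differ by an almost independent translation whose law has Fourier decay, which forces the measure to fill the leaf. The idea that two directions of contraction at one point force full dimension appears in the work of Hochman and Rapaport \cite{HR22} on planar self-affine measures. The almost independence is in the spirit of Ledrappier and Young \cite{LY85}, and the translation recalls the exponential drift of \cite{BQ11}. Sections \ref{S4} and \ref{S5} both rely on the spectral gap theorem of J.~Li \cite{Li22}.

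\section{Main results}

\subsection{Notation and conditions}
We equip $V=\R^d$ with its standard basis $(e_i)$ and Euclidean norm. Let $\mathfrak g$ be the Lie algebra of $\SL(V)$ and $K=\mathrm{SO}(d)$. Let $\mathfrak a$ be the space of diagonal matrices in $\mathfrak g$, and put $\alpha_i(t)=t_i-t_{i+1}$ for $t\in\mathfrak a$. We work under two conditions.

\begin{conditionA}[Finite support]
The support of $\mu$ is a finite subset of $\SL(V)$.
\end{conditionA}

\begin{conditionA}[Zariski density]
The semigroup generated by $\supp\mu$ is Zariski dense in $\SL(V)$.
\end{conditionA}

The Lyapunov vector $\lambda=(\lambda_1,\dots,\lambda_d)\in\mathfrak a$ then has strictly decreasing entries. We write $H$ for Shannon entropy, $I$ for mutual information, and
\[
h=\lim_{n\to\infty}H(G_n)/n=\inf_{n\geq1} H(G_n)/n .
\]
Let $\Pi=\{1,\dots,d-1\}$. For $S\subset\Pi$, let $\F_S$ be the variety of flags $(x_i)_{i\in S}$ with $\dim x_i=i$. It carries a $K$-invariant metric and a $K$-invariant probability measure $dx$. Thus $\F_{\{1\}}=\PP(V)$, and $\F=\F_\Pi$ consists of the complete flags. Let $\nu_S$ be the unique invariant probability measure of the walk on $\F_S$, and $\nu=\nu_{\{1\}}$.

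Cutting $\{1,\dots,d\}$ between $i$ and $i+1$ for every $i\in S$ divides it into \emph{blocks}. Set
\[
\Lambda_S=\sum_{\substack{p<q\ \text{in}\\ \text{different blocks}}}(\lambda_p-\lambda_q),\qquad
h_S=\sum_g\mu(g)\int\log\frac{dg\nu_S}{d\nu_S}\,dg\nu_S .
\]
In particular $\Lambda_{\{k\}}=d(\lambda_1+\dots+\lambda_k)$. The transfer operator $\LL$ on $L^1(\F_S,dx)$ is defined by $(\LL\varphi)\,dx=\mu*(\varphi\,dx)$.

\subsection{Absolute continuity and spectral gap}

\begin{theorem}\label{Thm-AC}
Assume {\bf A1}, {\bf A2} and $d\geq3$.
\begin{enumerate}
\item If $h<d\lambda_1$, then $\nu$ is singular.
\item If $h>d\lambda_1$, then there are $q>1$ and $s,c,C>0$ such that $\nu$ has a density $\varrho$ in the Sobolev space $W^{s,q}$, and
\begin{equation}\label{gap}
\Big\|\LL^n\varphi-\varrho\int\varphi\,dx\Big\|_q\leq Ce^{-cn}\|\varphi\|_q,\qquad \varphi\in L^q,\ n\geq1 .
\end{equation}
\end{enumerate}
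More generally, both assertions hold for $\nu_S$, with $\Lambda_S$ in place of $d\lambda_1$, whenever $S\neq\emptyset$ does not contain both $1$ and $d-1$. This covers all Grassmannians.
\end{theorem}

Assertion (1) is essentially known \cite{LL23}, and is included to show that (2) is sharp. We do not settle the critical case $h=d\lambda_1$. Nor do we prove absolute continuity when $d=2$, or when $S\supset\{1,d-1\}$.

\subsection{The entropy formula}

\begin{theorem}\label{Thm-Ent}
Assume {\bf A1} and {\bf A2}. Then $h_S=\min\{h,\Lambda_S\}$ for every $S\subset\Pi$.
\end{theorem}

\subsection{Coefficients and examples}

\begin{corollary}\label{Cor-Coef}
Assume {\bf A1}, {\bf A2} and $d\geq3$. Let $f_1,\dots,f_d$ be a basis of $V^*$ and $v\neq0$. The limit law of $\big(\langle f_i,G_nv\rangle/\langle f_d,G_nv\rangle\big)_{i<d}$ on $\R^{d-1}$ is absolutely continuous if $h>d\lambda_1$, and singular if $h<d\lambda_1$. In the first case, if $\R v$ is independent of the walk and has a bounded density, the convergence holds in total variation at an exponential rate.
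\end{corollary}

The condition $h>d\lambda_1$ holds, for instance, when $\mu$ is uniform on $k$ free generators of a semigroup, all of norm less than $k^{1/d}$. It is also stable, and it occurs on discrete groups.

\begin{corollary}\label{Cor-Ex}
Let $d\geq3$. Among the measures $\sum_{i=1}^kp_i\delta_{\gamma_i}$ satisfying {\bf A2}, the condition $h>d\lambda_1$ is open in the parameters $(p_i,\gamma_i)$. Moreover, every lattice of $\SL(V)$, for instance $\SL_3(\mathbb Z)$, carries a measure satisfying {\bf A1}, {\bf A2} and this condition.
\end{corollary}

\section{Auxiliary results}\label{S3}

Conditions {\bf A1} and {\bf A2} are assumed from now on. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Classical facts}
Let $W_n=g_1\cdots g_n$, which has the law of $G_n$. The Iwasawa cocycle $\sigma:\SL(V)\times\F\to\mathfrak a$ is defined by requiring that $g$ multiply volumes in $\eta_i$ by $\exp(\sigma_1+\dots+\sigma_i)(g,\eta)$. Every irreducible representation $E$ of $\SL(V)$ is strongly irreducible and proximal for $\mu$. The following facts can be found in \cite[Chapters 4, 10, 13 and 14]{BQ16}. They also apply to the laws of $g_1^{-1}$ and of the transpose $g_1^{\top}$.

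(F1) There is a random flag $\xi$ such that $W_n\eta\to\xi$ a.s., for each $\eta\in\F$. On $\F_S$, on $\PP(E)$, and hence on finite products of these spaces, the invariant measure is unique. It is the law of the image of $\xi$, where a flag is sent to its highest weight line in $\PP(E)$. The flag $X_n=W_n^{-1}\xi$ has law $\nu_\Pi$ and is independent of $g_1,\dots,g_n$. The Jacobian $J_g$ of $g$ on $\F_S$ satisfies $\E\log J_{g_1}(X_{1,S})=-\Lambda_S$.

(F2) There is $c_0>0$ such that for every $\ee>0$ the following holds outside an event of exponentially small probability, uniformly in $\eta\in\F$ and in the unit vector $v\in E$. The quantities $\sigma(G_m,\eta)/m$, $\log\|G_m\|_E/m$ and $\log\|G_mv\|/m$ are within $\ee$ of their limits, and $\R G_mv$ is within $e^{-c_0m}$ of the top singular direction of $G_m$.

(F3) For every $\ee>0$, the probability that $\R G_mv$ is within $e^{-\ee m}$ of a given hyperplane of $E$ is exponentially small, uniformly in $v$ and the hyperplane. The invariant measure of the $r$-neighbourhood of a hyperplane is at most $Cr^c$. In particular $\nu_\Pi$ vanishes on proper algebraic subsets.

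\subsection{Bruhat coordinates}
Let $\eta_0$ be the standard flag and $\N$ the group of lower triangular unipotent matrices. A flag in the open cell is written uniquely as $\eta=Z(\eta)\eta_0$ with $Z(\eta)\in\N$. Given $k_0\in K$, decompose
\[
k_0W_j=\mathbf n_ja_jk_j,\qquad \mathbf n_j\in\N,\quad a_j\in\exp\mathfrak a,\quad k_j\in K .
\]
Then $k_j^{\top}\eta_0=W_j^{\top}k_0^{\top}\eta_0$ and $\log a_j=\sigma(W_j^{\top},k_0^{\top}\eta_0)=j\lambda+o(j)$ a.s. With $Z_j=Z(k_jX_j)$, we have
\begin{equation}\label{bruhat}
Z_0=\mathbf n_j\,a_jZ_ja_j^{-1}.
\end{equation}
Unless stated otherwise, $k_0$ is independent of $(g_j)$ and follows an invariant law of the Markov chain $(k_j)$ on the compact space $K$. The sequence $(g_{j+1},k_j,Z_j)$ is then stationary. Let $\G_j=\sigma(k_0,g_1,\dots,g_j)$.

Given $S$, let $\N^S$ be the block diagonal subgroup of $\N$, and $\N_S$ the normal subgroup whose diagonal blocks are identity matrices. Let $Y_j\in\N_S$ be the component of $Z_j$ in $\N=\N_S\N^S$. It is a coordinate for the partial flag $k_jX_{j,S}$. Writing $\mathbf n_j=c_jl_j$ in the same way, we get from \eqref{bruhat}
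\begin{equation}\label{bruhatS}
Y_0=c_j\,(l_ja_j)Y_j(l_ja_j)^{-1}.
\end{equation}
Moreover $l_j$ converges in probability to the $\N^S$-component $l_\infty$ of $Z_0$.

\subsection{Entropy estimates}
All entropies and informations below are implicitly conditioned on $k_0$. We have $h_S=I(g_1;\xi_S)$, and by the chain rule
\begin{equation}\label{chain}
I(\G_n;\xi_S)=I(W_n;\xi_S)=nh_S .
\end{equation}
Hence $h_S\leq h$. Also $n(h_{S\cup\{r\}}-h_S)=I(\G_n;\xi_r\mid\xi_S)$. Since $\xi$ is a function of $(g_j)$, it follows that $h_{S\cup\{r\}}=h_S$ if and only if $\xi_r$ is a.s.\ a function of $\xi_S$.

A sequence of random matrices $T=T_n$ is \emph{tempered} if $n^{-1}\log^+\|T\|\to0$ in probability. For $r\geq e^{-Cn}$, let $[T]_r$ be $T$ with its entries rounded down to multiples of $r$, with a default value if $\|T\|>e^n$. We use two elementary facts without further comment.

First, suppose that $T$ takes at most $e^{Cn}$ values and that, with probability $1-o(1)$, it lies in a set of at most $M$ values determined by $T'$. Then $H(T\mid T')\leq\log M+o(n)$. If $M=e^{o(n)}$, we say that $T'$ \emph{almost determines} $T$.

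Second, if $I(T;T'\mid\HH)=o(n)$, then with probability $1-o(1)$ the density of the conditional joint law with respect to the product of its marginals is at most $e^{o(n)}$ at $(T,T')$.

\begin{lemma}\label{Lem-Info}
Let $U\subset\N_S$ be a closed subgroup, possibly trivial, normalized by $\N^S$ and $\exp\mathfrak a$. Let $0\leq m\leq m'\leq Cn$, and let $T=T_n$ be a random variable. Assume that for $m\leq j<m'$ there is a $\sigma(\G_j,T)$-measurable point $B_j\in\N_S/U$ whose distance to $Y_jU$ tends to $0$ in probability as $n\to\infty$, uniformly in $j$. Then
\[
I(\G_{m'};T\mid\G_m)\geq I(\G_{m'};Y_0U\mid\G_m)-o(n).
\]
For trivial $U$, the information on the right equals $(m'-m)h_S$.
\end{lemma}

\begin{proof}
As $g_{j+1}$ is independent of $\G_j$, we have $I(g_{j+1};T\mid\G_j)\geq I(g_{j+1};k_j,B_j)$, where the latter is unconditional. The law of $(g_{j+1},k_j,B_j)$ tends to that of $(g_1,k_0,Y_0U)$. By lower semicontinuity of mutual information, the lower bound is at least $I(g_1;Y_0U\mid k_0)-o(1)$. By \eqref{bruhatS}, $Y_0U$ and $Y_jU$ determine each other given $\G_j$. So $I(g_1;Y_0U\mid k_0)=I(g_{j+1};Y_0U\mid\G_j)$ by stationarity. Now sum over $j$.
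\end{proof}

The next lemma says that a lack of entropy is visible in every window of scales.

\begin{lemma}\label{Lem-Sparse}
Assume $h_S<\Lambda_S$, and let $D=\dim\F_S$. There is $a>0$ such that, for all large $R$ and $0<r\leq R^{-2}$, some set $\Sigma$ with $\nu_S(\Sigma)\geq a$ has the following property: its intersection with any ball of radius $rR$ is covered by $R^{D-a}$ balls of radius $r$. In particular, $\nu_S$ is singular.
\end{lemma}

\begin{proof}
Put $\beta=\Lambda_S-h_S$. Choose $L>\beta$ such that $g^{\pm1}$ is $e^L$-Lipschitz for all $g\in\supp\mu$. Let $k=\lfloor L^{-1}\log R\rfloor$ and $r'=re^{Lk}\leq e^{-Lk}$. Let $\mathcal D_r$ be the Voronoi partition of a maximal $r$-separated set.

Write $\xi_S=W_kx$ with $x=X_{k,S}$. Every cell of $\mathcal D_r$ which meets $W_k\mathcal D_{r'}(x)$ lies in $W_kB(x,4r')$, and $J_{W_k}$ varies by a bounded factor on $B(x,4r')$. There are thus at most $CJ_{W_k}(x)e^{DLk}$ such cells. By \eqref{chain} and (F1),
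\[
H(\nu_S,\mathcal D_r)\leq kh_S+H(\nu_S,\mathcal D_{r'})+(DL-\Lambda_S)k+C .
\]
A cell of $\mathcal D_r$ meets boundedly many cells of $\mathcal D_{r'}$. Hence $H(\nu_S,\mathcal D_r\mid\mathcal D_{r'})\leq(DL-3\beta/4)k$ for large $k$.

Let $\Sigma$ be the union of the atoms of $\mathcal D_r\vee\mathcal D_{r'}$ whose conditional measure in their $\mathcal D_{r'}$-cell is at least $e^{-(DL-\beta/2)k}$. Each cell contains at most $e^{(DL-\beta/2)k}$ of them, and Markov's inequality gives $\nu_S(\Sigma)\geq\beta/(4DL)$. This proves the first claim.

The volume of $\Sigma$ is at most $CR^{-a}$, so $\nu_S$ is not absolutely continuous. Its singular part is invariant under the walk, hence equals $\nu_S$ by uniqueness.
\end{proof}

\subsection{Fourier estimates}
We use the following consequence of \cite[Theorem 1.4]{Li22}, which holds for Zariski dense measures with an exponential moment on a split semisimple group.

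\begin{lemma}[\cite{Li22}]\label{Lem-Li}
There are $b_0,c,C>0$ such that, for all $b\in\mathfrak a^*$ with $|b|\geq b_0$, all Lipschitz functions $\varphi$ on $\F$, all $\eta\in\F$ and $m\geq1$,
\[
\big|\E\big[e^{ib(\sigma(G_m,\eta))}\varphi(G_m\eta)\big]\big|\leq C|b|^Ce^{-cm}\big(\|\varphi\|_\infty+\mathrm{Lip}\,\varphi\big).
\]
\end{lemma}

\begin{lemma}\label{Lem-Osc}
Let $\ell_1,\dots,\ell_r\in\mathfrak a^*$ be linearly independent. There is $\kappa_0>0$ such that for each $\kappa\in(0,\kappa_0)$ the following holds for some $c>0$ and all large $m$. Let $t_i\in[-\infty,\infty)$ satisfy $\kappa m\leq\max_it_i\leq\kappa_0m$. Let $\varphi_i:\F\to\R$ satisfy $|\varphi_i|\leq\kappa m/4$ and $\mathrm{Lip}\,\varphi_i\leq e^{\kappa_0m}$. For $\eta\in\F$, put $s_i=\ell_i(\sigma(G_m,\eta)-m\lambda)+\varphi_i(G_m\eta)$. Then
\[
\Big|\E\prod_{i=1}^r\cos\big(e^{t_i+s_i}\big)\Big|\leq e^{-cm}.
\]
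\end{lemma}

\begin{proof}
Let $\psi$ be a smooth function equal to $1$ on $[-1/3,1/3]$ and supported in $[-1/2,1/2]$. By (F2), we may replace the product with $\Psi(s)=\prod_i\psi(s_i/\kappa m)\cos(e^{t_i+s_i})$. Then
\[
|\E\Psi(s)|\leq\int|\widehat\Psi(b)|\,|\E e^{ib\cdot s}|\,db .
\]
For bounded $b$, one integration by parts in the variable with the largest $t_i$ gives $|\widehat\Psi(b)|\leq m^Ce^{-\kappa m/2}$. For large $b$, Lemma \ref{Lem-Li} gives $|\E e^{ib\cdot s}|\leq C|b|^Ce^{(\kappa_0-c)m}$. Also $\int|b|^C|\widehat\Psi(b)|\,db\leq e^{C'\kappa_0m}$, because each derivative of $\Psi$ costs at most a factor $e^{2\kappa_0m}$. Here $c$ and $C'$ do not depend on $\kappa_0$, and we take $\kappa_0<c/(C'+1)$.
\end{proof}

The second estimate below is a case of the Fourier decay proved in \cite{Li22}. We derive the form we need by Li's Cauchy--Schwarz argument. Put $\chi=\lambda_1-\lambda_d$.

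\begin{lemma}\label{Lem-Fourier}
{\rm(1)} There is $\kappa_1>0$ such that, for each $\kappa\in(0,\kappa_1)$, there is $c>0$ with
\[
\big|\E\cos\ell\big(\Ad(W_m^{-1})A\big)\big|\leq e^{-cm}
\]
for all large $m$ and all $A\in\mathfrak g$, $\ell\in\mathfrak g^*$ such that $e^{\kappa m}\leq\|\ell\|\|A\|e^{\chi m}\leq e^{\kappa_1m}$.

{\rm(2)} There is $\kappa_2>0$ such that, for all $k\in K$ and $\zeta\in\R^{d-1}$,
\[
\Big|\E\exp\Big(i\sum_j\zeta_jZ(k\xi)_{j+1,j}\Big)\Big|\leq C|\zeta|^{-\kappa_2}.
\]
\end{lemma}

\begin{proof}
(1) Assume $\|\ell\|=1$, and let $\ee$ be small compared with $\kappa$. Write $W_m^{-1}=u_2u_1$, with independent factors of lengths $m_1=\lfloor m/2\rfloor$ and $m_2=m-m_1$. The top singular direction of $\Ad u_1$ is a nilpotent matrix of rank one. So by (F2), outside an exponentially small event, $\|\Ad u_2\|\leq e^{\chi m_2+\ee m}$ and
\[
\Ad(u_1)A=t\big(v\otimes f+O(e^{-c_0m_1})\big),\qquad \big|\log(t/\|A\|)-\chi m_1\big|\leq\ee m .
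\]
Here $v\in V$ and $f\in V^*$ are unit vectors with $f(v)=0$. For small $\kappa_1$, the error term changes the phase by an exponentially small amount.

Take a flag $\eta$ with $\eta_1=\R v$ and $\eta_{d-1}=\ker f$. The rule $\Delta(\eta)=|\ell(v\otimes f)|$ defines a Lipschitz function on $\F$, and
\[
\big|\ell\big(\Ad(u_2)(v\otimes f)\big)\big|=e^{(\sigma_1-\sigma_d)(u_2,\eta)}\Delta(u_2\eta).
\]
By (F3), we may replace $\log\Delta$ with $\log\max\{\Delta,e^{-\ee m}\}$. It remains to apply Lemma \ref{Lem-Osc} to $u_2$, conditionally on $u_1$.

(2) Use \eqref{bruhat} with $k_0=k$. It gives
\[
(Z_0)_{j+1,j}=(\mathbf n_m)_{j+1,j}+e^{-\alpha_j(\log a_m)}(Z_m)_{j+1,j}.
\]
Condition on $W_m$ and apply the Cauchy--Schwarz inequality. Then add the nonnegative terms obtained by changing the signs of the $\zeta_j$. The square of the left side of (2) is thus at most
\[
2^{d-1}\,\E\prod_j\cos\big(\zeta_je^{-\alpha_j(\log a_m)}\Delta_j\big),\qquad
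\Delta_j=\big|Z(k_mX)_{j+1,j}-Z(k_mX')_{j+1,j}\big|,
\]
where $X,X'$ are fresh independent flags of law $\nu_\Pi$.

Let $x,x'$ be unit vectors of $\wedge^jV$ representing their $j$-th subspaces. By Cramer's rule,
\[
\Delta_j=\frac{|P(x)Q(x')-P(x')Q(x)|}{|Q(x)|\,|Q(x')|},
\]
where the orthonormal forms $Q$ and $P$ are the exterior products of the rows $1,\dots,j$ and $1,\dots,j-1,j+1$ of $k_m$. For fixed $X,X'$, the three absolute values are bounded Lipschitz functions of the flag $k_m^{\top}\eta_0$. By (F3), applied first to $x'$ and then to $x$, they exceed $e^{-\ee m}$ outside an exponentially small event. We may therefore truncate their logarithms as in (1).

Put $t_j=\log|\zeta_j|-m\alpha_j(\lambda)$, and let $m$ be the largest integer with $\max_jt_j\geq\kappa_0m/2$. For large $\zeta$, we have $m\asymp\log|\zeta|$ and $\max_jt_j\leq\kappa_0m$. Lemma \ref{Lem-Osc}, applied to the transposed walk, gives the result.
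\end{proof}

\section{Proof of the entropy formula for complete flags}\label{S4}

\begin{proposition}\label{Prop-Full}
If $h_\Pi<\Lambda_\Pi$, then $h_\Pi=h$.
\end{proposition}

In this section we assume $h_\Pi<\Lambda_\Pi$. We identify $\mathfrak g$ with $\R^{d^2-1}$, with the supremum norm $|\cdot|$. Let $u$ and $X$ be independent, with laws $\mu^{*m}$ and $\nu_\Pi$. For $A\in\mathfrak g$, let $P_A$ be the law of
\[
O_A=\big(u,\ \exp(\Ad(u^{-1})A)X\big).
\]

\subsection{Distinguishing two displacements}

\begin{lemma}\label{Lem-Sep}
There are $a,c,\kappa,C_1>0$ with the following property. Let $m$ be large, $R=\lfloor e^{\kappa m}\rfloor$, $0<r\leq e^{-C_1m}$ and $|A_0|\leq e^{-C_1m}$. Then there is a Borel set $\Omega$ such that
\[
P(\Omega)\geq a,\qquad \int_\Omega\sqrt{dP\,dP'}\leq e^{-cm},
\]
whenever $P$ is a mixture of laws $P_A$ with $|A-A_0|\leq r/R$, and $P'$ is a mixture of laws $P_A$ with $|A-A_1|\leq r/R$, for some $A_1$ with $r\leq|A_1-A_0|\leq rR^4$.
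\end{lemma}

\begin{proof}
Take $\kappa=\kappa_1/6$. Applying $\exp(-\Ad(u^{-1})A_0)$ to the second coordinate replaces $A$ with $\log(e^{-A_0}e^A)$, which changes distances by a factor at most $2$. So we may assume $A_0=0$.

Put $\rho=re^{\chi m}$ and $\delta=\rho R^{-1/2}$, and take $C_1$ so large that $\rho R^{11}\leq1$. Call $u$ good if $\|\Ad u^{-1}\|\leq e^{\chi m}R^{1/4}$; this has probability $1-o(1)$. For good $u$, changing $A$ by $2r/R$ moves the flag in $O_A$ by at most $\delta$.

Lemma \ref{Lem-Sparse} provides a set $\Sigma$ with $\nu_\Pi(\Sigma)\geq2a$, whose $C\delta$-neighbourhood $\Sigma^{C\delta}$ occupies a proportion at most $R^{-c}$ of every ball of radius $\delta R^{1/4}$. Let $\Omega=\{u\text{ good}\}\times\Sigma^\delta$. Then $P(\Omega)\geq a$. With $\gamma=\exp(\Ad(u^{-1})A_1)$, the Cauchy--Schwarz inequality on each cell gives
\begin{equation}\label{cells}
\int_\Omega\sqrt{dP\,dP'}\leq\E\Big[\mathbf 1_{\{u\text{ good}\}}\sum_{b\in\mathcal D_\delta,\ b\cap\Sigma^\delta\neq\emptyset}\sqrt{\nu_\Pi(b^\delta)\,\nu_\Pi(\gamma^{-1}b^\delta)}\Big].
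\end{equation}

Cover $\F$ by balls $Q$ of radius $\rho R^5$ such that the balls $5Q$ have bounded overlap. In normal coordinates on $5Q$, and for good $u$,
\[
\gamma^{-1}x=x-v_u+O(\rho^2R^{10})=x-v_u+O(\delta).
\]
Here $v_u$ is the value of the vector field $\Ad(u^{-1})A_1$ at the centre of $Q$, and $|v_u|\leq\rho R^5$. Put
\[
F(x)=\big(\delta^{-\dim\F}\nu_\Pi(B(x,C\delta))\big)^{1/2}\mathbf 1_{4Q}(x),\qquad F_1=F\mathbf 1_{\Sigma^{C\delta}},
\]
so that $\|F\|_2^2\leq C\nu_\Pi(5Q)$. Let $\phi$ be a probability density which is positive on the closed unit ball and has compactly supported Fourier transform. Let $\phi_\delta$ be its rescaling to size $\delta$. For large $C$, the cells meeting $Q$ contribute to \eqref{cells} at most
\[
C\,\E\sum_\pm\int F_1(x)\,(F*\phi_\delta)(x\pm v_u)\,dx
\leq C\int_{|\zeta|\leq C/\delta}|\widehat F_1|\,|\widehat F|\,\big|\E\cos(\zeta\cdot v_u)\big|\,d\zeta .
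\]
We have used positivity to add the second sign and to drop the restriction on $u$.

Since the action on $\F$ is transitive, $\zeta\cdot v_u=\ell(\Ad(u^{-1})A_1)$ with $\|\ell\|\asymp|\zeta|$. If $R^{-1/4}\leq\delta|\zeta|\leq C$, then $cR^{1/4}\leq\|\ell\|\|A_1\|e^{\chi m}\leq CR^{9/2}$. The cosine average is then at most $e^{-cm}$, by Lemma \ref{Lem-Fourier}(1). For the lower frequencies, let $\omega$ be the uniform probability on the ball of radius $\delta R^{1/4}$. Sparseness and the Cauchy--Schwarz inequality give
\[
\int_{\delta|\zeta|\leq R^{-1/4}}|\widehat F_1|^2\,d\zeta\leq C\|F_1*\omega\|_2^2\leq CR^{-c}\|F_1\|_2^2 .
\]
The contribution of $Q$ is therefore at most $Ce^{-cm}\nu_\Pi(5Q)$. Summing over $Q$ ends the proof.
\end{proof}

\subsection{Summation over all scales}
The next lemma requires no lower bound on the distances between atoms. This is why no separation hypothesis is needed.

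\begin{lemma}\label{Lem-Gain}
For every $C_2>0$ there is $c_1>0$ such that the following holds for large $m$. Let $A$ be a discrete random element of $\mathfrak g$, independent of $(u,X)$, with $|A|\leq e^{-C_1m}$ and with all atoms of mass at least $e^{-C_2m}$. Then $I(A;O_A)\geq c_1H(A)$.
\end{lemma}

\begin{proof}
Let $\theta$ be the law of $A$, and $r_j=2e^{-C_1m}R^{-j}$. For an atom $x$ and $j\geq0$ define, with closed balls,
\[
\iota_j(x)=\log\frac{\theta B(x,r_j)}{\theta B(x,r_{j+1})},\qquad
\hat\iota_j(x)=\log\frac{\theta B(x,r_{j-1})}{\theta B(x,r_{j+2})}.
\]
Then $H(A)=\sum_j\int\iota_j\,d\theta$. Let $L_j=\{\hat\iota_j\geq\log2\}$. We first show that
\begin{equation}\label{light}
H(A)\leq3\sum_j\int_{L_j}\hat\iota_j\,d\theta .
\end{equation}
Two atoms $x,x'\notin L_j$ within $2r_j$ of each other are in fact within $r_{j+1}$. Otherwise their balls of radius $r_{j+2}$ would be disjoint, and each would be heavier than the other. Hence, for $x\notin L_j$,
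\[
\iota_j(x)\leq\theta\big(L_j\cap B(x,r_j)\big)/\theta B(x,r_{j+1}).
\]
The atoms outside $L_j$ in any given ball of radius $r_j$ are within $r_{j+1}$ of one another. Exchanging the sums therefore gives $\int_{L_j^c}\iota_j\,d\theta\leq\theta(L_j)$, and \eqref{light} follows.

Let $\mathcal Q_j$, $j\geq-2$, be the nested partitions of $\mathfrak g$ into cubes of side $r_j$, all translated by one vector. By the chain rule,
\begin{equation}\label{five}
\sum_{j\geq0}I\big(\mathcal Q_{j+3}(A);O_A\mid\mathcal Q_{j-2}(A)\big)\leq5\,I(A;O_A).
\end{equation}
Condition on $A\in Q\in\mathcal Q_{j-2}$. Let $\theta_b$ be the conditional probabilities of the cubes $b\in\mathcal Q_{j+3}$, and $P_b$ the law of $O_A$ given $A\in b$. Let $p_b$ be the density of $P_b$ with respect to $\bar P=\sum_b\theta_bP_b$. Set
\[
\Phi=\sum_b\theta_b\sqrt{p_b},\qquad d\tilde P_b=\sqrt{p_b}\,\Phi\,d\bar P=\sum_{b'}\theta_{b'}\sqrt{dP_b\,dP_{b'}} .
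\]
The measure $\tilde P_b$ has mass at most $1$, so $D_b=\int\log(dP_b/d\tilde P_b)\,dP_b\geq0$. Since $\sum_b\theta_bp_b=1$, Jensen's inequality gives $-\log\Phi\leq\frac12\sum_b\theta_bp_b\log p_b$. Consequently
\begin{equation}\label{jensen}
\sum_b\theta_bD_b\leq\sum_b\theta_b\int\log p_b\,dP_b=I\big(\mathcal Q_{j+3}(A);O_A\mid A\in Q\big).
\end{equation}

Suppose that $b$ contains an atom $x\in L_j$ with $B(x,r_{j-1})\subset Q$. The cubes contained in $B(x,r_{j+2})$ have total weight at most $e^{-\hat\iota_j(x)}\leq1/2$. Lemma \ref{Lem-Sep}, with $A_0=x$ and $r=r_{j+2}$, applies to $P_b$ and $P_{b'}$ for each other cube $b'$. For such cubes it also gives $\int\sqrt{dP_b\,dP_{b'}}\leq\sqrt{1-a}+e^{-cm}$. Thus $\tilde P_b$ has mass at most $1-a/5$, while
\[
P_b(\Omega)\geq a,\qquad\tilde P_b(\Omega)\leq e^{-\hat\iota_j(x)}+e^{-cm}.
\]
The log-sum inequality now yields both $D_b\geq a/5$ and $D_b\geq a\min\{\hat\iota_j(x),cm\}-2\log2$. As $\hat\iota_j\leq C_2m$, we obtain $D_b\geq c'\hat\iota_j(x)$, with $c'>0$ independent of $m$.

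Finally, choose the translation uniformly in a cube of side $r_{-2}$. For each $x$ and $j$, the inclusion $B(x,r_{j-1})\subset\mathcal Q_{j-2}(x)$ has probability at least $1/2$. Averaging \eqref{five} and \eqref{jensen}, and using \eqref{light}, we get $I(A;O_A)\geq c'H(A)/30$.
\end{proof}

\subsection{Proof of Proposition \ref{Prop-Full}}
Suppose that $h>h_\Pi$, and fix $\ee>0$ with $(d^2+1)\ee<h-h_\Pi$. Take a maximal $e^{-\ee n}$-separated subset of $\SL(V)$ for a left invariant Riemannian metric. Let $\bar W$ be its point nearest to $W_n$, and write $W_n=\bar We^A$ with $|A|\leq Ce^{-\ee n}$.

By \eqref{bruhat}, $W_n=k_0^{-1}Z_0a_nZ_n^{-1}k_n$. In probability, this is at distance $o(n)$ from $k_0^{-1}Z_0e^{n\lambda}$. A volume count gives $H(\bar W\mid\xi)\leq d^2\ee n$ for large $n$. By \eqref{chain}, $H(\bar W)\leq nh_\Pi+d^2\ee n$, whence $H(A\mid\bar W)\geq\ee n$.

Let $m=\lfloor\ee_1n\rfloor$, $u=g_{n+1}\cdots g_{n+m}$ and $X=X_{n+m}$. We take $\ee_1>0$ so small that $|A|\leq e^{-C_1m}$ and $\|\Ad u^{-1}\|\leq e^{\ee n/2}$. Since $\xi=\bar Wu\exp(\Ad(u^{-1})A)X$, Lemma \ref{Lem-Gain}, applied conditionally on $\bar W$, shows that
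\begin{equation}\label{lowerinfo}
I(W_n;\xi\mid\bar W,u)\geq c_1\ee n .
\end{equation}

We now prove that the left side is $o(n)$. Resample $W_n$ from its conditional law given $\bar W$, call the result $W'$, and set $T=W'uX$. For $j<n+m$, put $g=g_{j+1}\cdots g_{n+m}$. Then $X_j=gX$ and $W_j^{-1}T=g\gamma X$, where $\gamma=u^{-1}W_n^{-1}W'u$ tends uniformly to the identity.

For unit vectors $v,v'$ in an exterior power of $V$,
\[
d(\R gv,\R gv')\leq\frac{\|g\|^2}{\|gv\|\|gv'\|}\,d(\R v,\R v'),
\]
and $\|gv\|/\|g\|$ is at least the distance from $v$ to a hyperplane depending only on $g$. Since $X$ is independent of $g$, (F3) implies that $d(W_j^{-1}T,X_j)\to0$ in probability, uniformly in $j$. Lemma \ref{Lem-Info} gives $I(\G_{n+m};T)\geq(n+m)h_\Pi-o(n)$.

Given $(\bar W,u)$, the variable $T$ is independent of $\G_{n+m}$. Moreover $(\bar W,u,T)$ has the law of $(\bar W,u,\xi)$. So $I(\bar W,u;\xi)\geq(n+m)h_\Pi-o(n)$, whereas $I(W_n,u;\xi)=(n+m)h_\Pi$ by \eqref{chain}. Their difference is the left side of \eqref{lowerinfo}, and we have a contradiction. \qed

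\section{Proof of the entropy formula for partial flags}\label{S5}

Call $S$ \emph{closed} if no $\xi_r$ with $r\in\Pi\setminus S$ is a.s.\ a function of $\xi_S$.

\begin{proposition}\label{Prop-Partial}
If $S$ is closed and $\emptyset\neq S\neq\Pi$, then there is $i\in S$ such that
$h_S-h_{S\setminus\{i\}}\geq\Lambda_S-\Lambda_{S\setminus\{i\}}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Thm-Ent}]
The bound $h_S\leq\min\{h,\Lambda_S\}$ follows from \eqref{chain} and \cite{LL23}. In Proposition \ref{Prop-Partial} we have $h_S>h_{S\setminus\{i\}}$, so $S\setminus\{i\}$ is again closed. By induction, $h_S\geq\Lambda_S$ for every closed $S\neq\Pi$.

For general $S$, let $\bar S$ be the set of all $r$ such that $\xi_r$ is a function of $\xi_S$. It is closed, and $h_S=h_{\bar S}$. If $\bar S\neq\Pi$, then $h_S\geq\Lambda_{\bar S}\geq\Lambda_S$. If $\bar S=\Pi$, then $h_S\geq\min\{h,\Lambda_\Pi\}$ by Proposition \ref{Prop-Full}.
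\end{proof}

In the rest of this section, $S$ is as in Proposition \ref{Prop-Partial}.

\subsection{General position}
We put $\xi_0=0$ and $\xi_d=V$.

\begin{lemma}\label{Lem-Gen}
Let $\{j+1,\dots,j'\}$ be a block. Almost surely, the conditional law of the line $\xi_{j+1}/\xi_j$ given $\xi_S$ vanishes on all proper subspaces of $\xi_{j'}/\xi_j$.
\end{lemma}

\begin{proof}
Let $m_x$ be the law of $\xi$ given $\xi_S=x$. Call a subspace $x_j\subsetneq E\subsetneq x_{j'}$ charged at $x$ if $m_x(\xi_{j+1}\subset E)>0$. Suppose that the lemma fails. Let $r$ be the least dimension in which charged subspaces exist for a set of $x$ of positive measure.

By minimality, for almost every $x$ there are at most countably many charged subspaces of dimension $r$, and $\xi_{j+1}$ a.s.\ lies in at most one of them, say $E(\xi)$. For $g\in\supp\mu$ we have $g\nu_\Pi\ll\nu_\Pi$, hence $gm_x\ll m_{gx}$ for almost every $x$. Thus $E(g\xi)=gE(\xi)$ a.s.\ where $E(\xi)$ is defined. By ergodicity it is defined a.s. The law of $(\xi,E(\xi))$ is then invariant, so $E(\xi)=\xi_r$ by (F1).

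Given $\xi_S$, the subspace $\xi_r$ is therefore described by an integer $M$. For every $M_0$,
\[
n(h_{S\cup\{r\}}-h_S)=I(\G_n;M\mid\xi_S)\leq\log(M_0+1)+Cn\,\PP(M>M_0).
\]
Letting $n\to\infty$ and then $M_0\to\infty$ gives $h_{S\cup\{r\}}=h_S$. This contradicts closedness.
\end{proof}

\subsection{A subgroup and a convolution lemma}
Define $\lambda^S\in\mathfrak a$ by $\alpha_i(\lambda^S)=\alpha_i(\lambda)$ for $i\in S$, and $\alpha_i(\lambda^S)=0$ otherwise. A \emph{position} is a matrix entry $(q,p)$ with $p<q$ in different blocks. Let
\[
\vartheta=\min_{(q,p)}\frac{\lambda^S_p-\lambda^S_q}{\lambda_p-\lambda_q}\in(0,1),
\]
and let $\mathcal R$ be the set of positions where the minimum is attained. For $i\in S$, let $p_i$ be the first index in the block of $i$, and $q_i$ the last index in the block of $i+1$. Put $b_i=(q_i,p_i)$ and $J=\{i\in S:b_i\in\mathcal R\}$. Since $\vartheta<1$, we have $b_i\neq(i+1,i)$ for $i\in J$.

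For any position $(q,p)$, summing over the $i\in S$ with $p\leq i<q$,
\[
\lambda_p-\lambda_q\leq\sum_i(\lambda_{p_i}-\lambda_{q_i})\leq\vartheta^{-1}\sum_i\alpha_i(\lambda)=\vartheta^{-1}(\lambda^S_p-\lambda^S_q).
\]
So $(q,p)\in\mathcal R$ exactly when $p$ is first in its block, $q$ is last in its block, the blocks in between are singletons, and all these $i$ belong to $J$. In particular $J\neq\emptyset$. No $i\in J$ lies between two singletons, so at most two indices $i$ occur.

Let $E_b$ denote the elementary matrices. It follows that
\[
U=1+\mathrm{span}\{E_b:b\in\mathcal R\}
\]
is a subgroup of $\N_S$, and a direct product of lines and three-dimensional Heisenberg groups. It is normalized by $\exp\mathfrak a$ and centralized by $\N^S$. The map $x\mapsto\bar x=(x_{b_i})_{i\in J}$ identifies $U/[U,U]$ with $\R^J$.

Solving for the entries by increasing $q-p$, we write each $Y\in\N_S$ uniquely as $Y=\mathsf s(Y)\mathsf u(Y)$, where $\mathsf u(Y)\in U$ and $\mathsf s(Y)$ vanishes on $\mathcal R$. Both maps are polynomial and commute with conjugation by $\exp\mathfrak a$, and $\mathsf s(Y)$ depends only on $YU$.

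From now on $\delta=e^{-\ee n}$ with $\ee>0$ fixed, and $[\,\cdot\,]=[\,\cdot\,]_\delta$.

\begin{lemma}\label{Lem-Conv}
Let $\gamma,\beta$ be tempered random elements of $U$, and $\HH=\HH_n$ a $\sigma$-field. Assume that $I([\gamma];[\beta]\mid\HH)$ and $I([\gamma];[\gamma\beta]\mid\HH)$ are $o(n)$. Assume also that there is an $\HH$-measurable measure $\omega_0$ on $\R^J$, of mass at most $1$, such that $|\widehat\omega_0(\zeta)|\leq e^{o(n)}|\zeta|^{-\kappa_2}$ and such that, with probability $1-o(1)$, the value $x=[\bar\gamma]$ satisfies
\begin{equation}\label{domin}
\PP([\bar\gamma]=x\mid\HH)\leq e^{o(n)}\omega_0(B(x,C\delta)).
\end{equation}
Then $H([\beta]\mid\HH)\geq\dim U\,\log(1/\delta)-o(n)$.
\end{lemma}

\begin{proof}
We work conditionally on $\HH$. Let $f,f'$ be the laws of $[\beta]$ and $[\gamma\beta]$. Let $\omega$ be the law of $[\gamma]$, restricted to the values of norm at most $e^{o(n)}$ for which \eqref{domin} holds. With probability $1-o(1)$, the triple $(x,y,z)=([\gamma],[\beta],[\gamma\beta])$ has norm at most $e^{o(n)}$, satisfies $\|xy-z\|\leq\delta e^{o(n)}$, and has conditional probability at most
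\[
e^{o(n)}\omega(x)\min\{f(y),f'(z)\}\leq e^{o(n)}\omega(x)\sqrt{f(y)f'(z)} .
\]
Fix $t>0$, and sum this bound over the triples with $f(y)>\delta^{\dim U-t}$. After spreading each lattice point uniformly over its $\delta$-cube, the sum is at most $e^{o(n)}\|\omega*F\|_2$. Here $F\geq0$ is a function on $U$ with $\|F\|_2\leq1$, whose support has Haar measure at most $\delta^t$. It suffices to show that $\|\omega*F\|_2\leq e^{-cn}$. Indeed, then $f([\beta])\leq\delta^{\dim U-t}$ with probability $1-o(1)$, and $t$ is arbitrary.

Choose an integer $k$ with $2k\kappa_2>|J|$, and let $\omega_1=(\check\omega*\omega)^{*k}$, where $\check\omega$ is the image of $\omega$ under inversion. By the spectral theorem,
\[
\|\omega*F\|_2^{2k}\leq\langle\omega_1*F,F\rangle .
\]
By \eqref{domin}, the image of $\omega$ in $\R^J$ is dominated by $e^{o(n)}$ times an average of translates of $\omega_0$. Fourier inversion shows that the image of $\omega_1$ in $\R^J$ has a density $\bar\omega_1\leq e^{o(n)}$. This density is supported in a ball of radius $e^{o(n)}$.

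Let $s=\dim[U,U]$, and let $F_\tau\in L^2(\R^J)$, $\tau\in\R^s$, be the partial Fourier transform of $F$ along $[U,U]$. Left translations act on $F_\tau$ by a unitary representation $\pi_\tau$, in which $[U,U]$ acts by the character $\tau$. Hence $\pi_\tau(\omega_1)=\int_{\R^J}w_\tau(x)\pi_\tau(x)\,dx$ with $|w_\tau|\leq\bar\omega_1$. On the one hand,
\[
|\langle\pi_\tau(\omega_1)F_\tau,F_\tau\rangle|\leq e^{o(n)}\|F_\tau\|_1^2\leq e^{o(n)}\delta^t .
\]
On the other hand, if $\tau_j\neq0$, the restriction of $\pi_\tau$ to the $j$-th Heisenberg factor is a multiple of the Schr\"odinger representation. Its orthogonality relations \cite[Chapter 1]{Fol89} give $\|\int_{\R^2}w(x)\pi_\tau(x)\,dx\|\leq C|\tau_j|^{-1/2}\|w\|_2$. Integrating over the other variables, we get $\|\pi_\tau(\omega_1)\|\leq e^{o(n)}|\tau|^{-1/2}$. By Plancherel's theorem, for every $T\geq1$,
\[
\langle\omega_1*F,F\rangle\leq e^{o(n)}\big(T^s\delta^t+T^{-1/2}\big).
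\]
It remains to take $T=\delta^{-t/(s+1)}$.
\end{proof}

\subsection{The leaves of $U$ are filled}

\begin{lemma}\label{Lem-Leaf}
If $\ee$ is small enough, then $H([\mathsf u(Y_0)]\mid Y_0U)\geq\dim U\,\log(1/\delta)-o(n)$.
\end{lemma}

\begin{proof}
Let $(g_j')$ be a copy of the sequence $(g_j)$, conditionally independent of it given $\xi_S$. Objects built from $(g'_j)$ and the same $k_0$ carry a prime. In particular $Y_0'=Y_0$.

Put $y=e^{-n\lambda^S}Y_0e^{n\lambda^S}$. Since $e^{n\lambda^S}$ commutes with $\N^S$, formula \eqref{bruhatS} becomes
\begin{equation}\label{zoom}
y=\tilde c_j\,l_j\,D_j(Y_j)\,l_j^{-1},\qquad 0\leq j\leq n .
\end{equation}
Here $\tilde c_j\in\N_S$ is $\G_j$-measurable, and $D_j$ is conjugation by $e^{-n\lambda^S}a_j$. It multiplies the entry $(q,p)$ by
\begin{equation}\label{rates}
\exp\big(n(\lambda_p^S-\lambda_q^S)-j(\lambda_p-\lambda_q)+o(n)\big).
\end{equation}
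Write $y=Bv$, where $B\in\N_S$ has integer entries and $v$ lies in a fixed bounded fundamental domain. We give $B$ a default value if $\|Y_0\|>e^n$. Let
\[
n_1=\lfloor\vartheta n\rfloor,\qquad n_2=n_1+\lceil\ee n/\min_i\alpha_i(\lambda)\rceil,\qquad \HH=\sigma(\G_{n_1},\G'_{n_1},B).
\]

\emph{Step 1: two coordinates on one leaf.}
Set $\beta=D_{n_1}(\mathsf u(Y_{n_1}))$. It is tempered, by \eqref{rates} and the definition of $\mathcal R$. As $l_{n_1}$ centralizes $U$, \eqref{zoom} gives $y=o\beta$, where
\[
o=\tilde c_{n_1}l_{n_1}D_{n_1}(\mathsf s(Y_{n_1}))l_{n_1}^{-1}
\]
is determined by $\G_{n_1}$ and the leaf $Y_0U$. Likewise $y=o'\beta'$. Therefore
\[
\gamma=\beta'\beta^{-1}=o'^{-1}o
\]
is a tempered element of $U$, determined by $\HH$ and $Y_0U$. We check the hypotheses of Lemma \ref{Lem-Conv}.

\emph{Step 2: independence.}
The identity $B=o\beta v^{-1}$, and \eqref{zoom} with $j=n$, show that
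\begin{equation}\label{Bdet}
H(B\mid\G_{n_1},Y_0U)=o(n),\qquad H(B\mid\G_n)=o(n).
\end{equation}
Also by \eqref{zoom}, $Y_j=\tilde Y_j\,D_j^{-1}(l_j^{-1}vl_j)$, where $\tilde Y_j$ is determined by $\G_j$ and $B$.

Fix $t>0$. For $j\leq n_1-tn$, the factor $D_j^{-1}(l_j^{-1}vl_j)$ tends to the identity in probability, uniformly in $j$. Lemma \ref{Lem-Info}, with $t\to0$, gives $I(\G_{n_1};B)\geq n_1h_S-o(n)$. Equivalently, $I(\G_{n_1};\xi_S\mid B)=o(n)$. By symmetry and conditional independence,
\begin{equation}\label{copyfree}
I\big(\G'_{n_1};(g_j)_{j\geq1}\mid B\big)=o(n).
\end{equation}

Now let $n_1\leq j<n_2$, and decompose $D_j^{-1}(l_j^{-1}vl_j)=s_ju_j$ by means of $\mathsf s$ and $\mathsf u$. By \eqref{rates}, with probability $1-o(1)$ we have $\|s_j-1\|\leq e^{(C\ee-c)n}$ and $\|u_j\|\leq e^{C\ee n}$, where $c,C$ do not depend on $\ee$. For small $\ee$, the coset $\tilde Y_jU=Y_j(u_j^{-1}s_j^{-1}u_j)U$ is thus close to $Y_jU$. By Lemma \ref{Lem-Info} and \eqref{Bdet},
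\begin{align*}
I(\G_{n_2};Y_0U\mid\G_{n_1},B)&=I(\G_{n_2};Y_0U,B\mid\G_{n_1})-I(\G_{n_2};B\mid\G_{n_1})\\
&\leq H(B\mid\G_{n_1},Y_0U)+o(n)=o(n).
\end{align*}
Formula \eqref{bruhat}, applied between the times $n_1$ and $n_2$, shows that $\G_{n_2}$ almost determines $[\beta]$. By \eqref{copyfree}, adding $\G'_{n_1}$ to the conditioning costs $o(n)$. Hence, using symmetry for the second estimate,
\begin{equation}\label{indep}
I([\beta];Y_0U\mid\HH)=o(n),\qquad I([\beta'];Y_0U\mid\HH)=o(n).
\end{equation}
Since $\gamma\beta=\beta'$, this gives the first two hypotheses of Lemma \ref{Lem-Conv}.

\emph{Step 3: the law of $\bar\gamma$.}
For $i\in S$ and $Y\in\N_S$, let $Y^{(i)}$ be the part of $Y$ with columns in the block of $i$ and rows in the block of $i+1$. The map $Y\mapsto Y^{(i)}$ is additive. Let $i\in J$. By \eqref{zoom} with $j=n_1$, up to an $\HH$-measurable term,
\[
\gamma_{b_i}=\beta'_{b_i}-\beta_{b_i}=\big(l_{n_1}'^{-1}y^{(i)}l'_{n_1}-l_{n_1}^{-1}y^{(i)}l_{n_1}\big)_{b_i}.
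\]
Next use \eqref{zoom} with $j=n$. All the factors \eqref{rates} in the part $(i)$ are exponentially small, except the one at $(i+1,i)$, which is $e^{o(n)}$. Let $\HH_1=\sigma(\HH,\G_n)$. For small $\ee$, with probability $1-o(1)$,
\begin{equation}\label{drift}
\big|\gamma_{b_i}-t_i-\tau_i(Z_n)_{i+1,i}\big|\leq\delta,\qquad i\in J,
\end{equation}
where $t_i$ and $\tau_i$ are $\HH_1$-measurable, and
\[
\tau_i=e^{o(n)}\Big(\Ad(l_{n_1}'^{-1}l_n)E_{i+1,i}-\Ad(l_{n_1}^{-1}l_n)E_{i+1,i}\Big)_{b_i}.
\]
Recall that $b_i\neq(i+1,i)$. So the last factor converges in probability to $w_{q_i,i+1}\,(w^{-1})_{i,p_i}$, where $w=l_\infty'^{-1}l_\infty$. The first of these two entries vanishes only if $\xi_{i+1}\subset\xi'_{q_i-1}$, and the second only if $\xi'_{p_i}\subset\xi_{i-1}$. Both events are negligible, by Lemma \ref{Lem-Gen} and conditional independence. Thus $\tau_i^{-1}$ is tempered.

By \eqref{Bdet} and \eqref{copyfree}, $I(X_n;\HH_1\mid\G_n)=o(n)$. So there is an event $\mathcal E$ of probability $1-o(1)$, on which \eqref{drift} holds and $|\tau_i|\geq e^{-o(n)}$, such that
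\[
\PP(X_n\in\cdot\,,\ \mathcal E\mid\HH_1)\leq e^{o(n)}\nu_\Pi .
\]
Let $\tilde X$ be a fresh flag of law $\nu_\Pi$. Let $\omega_0$ be the conditional law, given $\HH$, of $\big(t_i+\tau_iZ(k_n\tilde X)_{i+1,i}\big)_{i\in J}$, restricted to the event where all $|\tau_i|\geq e^{-o(n)}$. It has the required Fourier decay by Lemma \ref{Lem-Fourier}(2). Moreover
\[
\PP([\bar\gamma]=x,\ \mathcal E\mid\HH)\leq e^{o(n)}\omega_0(B(x,C\delta)).
\]
With probability $1-o(1)$, we have $\PP(\mathcal E\mid\HH,[\bar\gamma])\geq1/2$. This proves \eqref{domin}.

\emph{Step 4: conclusion.}
Lemma \ref{Lem-Conv} and \eqref{indep} give
\[
H([\beta]\mid\HH,Y_0U)\geq\dim U\,\log(1/\delta)-o(n).
\]
The conditioning determines $k_{n_1}$ and $Y_{n_1}U$. Given $\G_{n_1}$, the variable $[\mathsf u(Y_{n_1})]$ almost determines $[\beta]$. The lemma follows by stationarity.
\end{proof}

\subsection{Proof of Proposition \ref{Prop-Partial}}
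Fix $i\in J$, and put $b=b_i$ and $S'=S\setminus\{i\}$. Let $D$ be the dimension of the fibres of $\F_S\to\F_{S'}$. Write $Y_0=z'(1+z)$, where $z'\in\N_{S'}$ is the coordinate of $k_0\xi_{S'}$ and $z=Y_0^{(i)}\in\R^D$. We claim that
\begin{equation}\label{fibre}
H([z]\mid[z'])\geq D\log(1/\delta)-o(n).
\end{equation}

For $k\in K$ and $x\in\F_S$, let $Y\in\N_S$ be the coordinate of $kx$, and put $t=Y_b$ and $Y^\circ=Y(1-tE_b)$. Varying $t$ with $Y^\circ$ fixed defines a curve through $x$, the \emph{$k$-curve}, which lies in the fibre of $x$. Its tangent line at $x$ is a rational function of the flag $k^{\top}\eta_0$. The family of these lines is preserved by the stabilizer of $x$, which acts irreducibly on the tangent space of the fibre. Let $k^1,\dots,k^D$ be fresh independent copies of $k_0$. By (F3) for the transposed walk, the tangent lines of the $k^j$-curves at $\xi_S$ a.s.\ span that tangent space. We condition on the $k^j$, and denote the corresponding coordinates of $\xi_S$ by $(t_j,Y^\circ_j)$.

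The variable $\mathsf u(Y^\circ)=\mathsf u(Y)(1-tE_b)$ has only $\dim U-1$ free entries. So Lemma \ref{Lem-Leaf} gives $H([t_j]\mid[Y_j^\circ])\geq\log(1/\delta)-o(n)$. This is the largest possible value, hence it is also attained in each window of scales. For $r=\delta^{2^{-l}}$ with $l\geq1$ fixed, we thus have
\begin{equation}\label{window}
H\big([t_j]_{r^2}\mid[Y_j^\circ],[t_j]_r\big)\geq\log(1/r)-o(n).
\end{equation}
Let $\mathcal C=([z'],[z]_r)$. Take as a basis of $\R^D$ the tangent vectors of the $D$ curves at the point with coordinates $\mathcal C$, and let $z_1,\dots,z_D$ be the components of $z$ in this basis. By Taylor's formula, when $t_j$ varies by at most $r$ along the $k^j$-curve, each $z_{j'}$ with $j'\neq j$ varies by $O(r^2)$. The implied constants, and the condition number of the basis, are tight in $n$.

Hence the conditioning in \eqref{window} almost determines $\mathcal C$ and the $[z_{j'}]_{r^2}$ with $j'\neq j$. Together with $[z_j]_{r^2}$, these almost determine $[t_j]_{r^2}$. It follows that
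\[
H\big([z_j]_{r^2}\mid\mathcal C,([z_{j'}]_{r^2})_{j'\neq j}\big)\geq\log(1/r)-o(n).
\]
By the chain rule, $H([z]_{r^2}\mid[z'],[z]_r)\geq D\log(1/r)-o(n)$. Summing over $l\leq l_0$ and letting $l_0\to\infty$ proves \eqref{fibre}.

Now let $m=\lfloor\ee_1n\rfloor$, with $\ee_1$ small compared with $\ee$. By \eqref{bruhatS},
\[
z=c_m^{(i)}+(l_ma_m)Y_m^{(i)}(l_ma_m)^{-1}.
\]
The exponents $\lambda_p-\lambda_q$ of the positions in the part $(i)$ add up to $\Lambda_S-\Lambda_{S'}$. Counting $\delta$-cubes, we get
\[
H([z]\mid\G_m)\leq D\log(1/\delta)-m(\Lambda_S-\Lambda_{S'})+o(n).
\]
With \eqref{fibre}, this gives $I(\G_m;[z]\mid[z'])\geq m(\Lambda_S-\Lambda_{S'})-o(n)$. For $j\leq m$, the map $W_j^{-1}$ is $\delta^{-1/2}$-Lipschitz on $\F_{S'}$. So Lemma \ref{Lem-Info} gives $I(\G_m;[z'])\geq mh_{S'}-o(n)$. The sum of these two informations is at most $I(\G_m;\xi_S)=mh_S$, and the proposition follows. \qed

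\section{Proof of the absolute continuity}\label{S6}

Assertion (1) of Theorem \ref{Thm-AC} follows from $h_S\leq h$ and Lemma \ref{Lem-Sparse}. For (2), assume $h>\Lambda_S$, and put $S^+=S\cup\{1,d-1\}\neq S$. Since $\Lambda_{S^+}>\Lambda_S$, Theorem \ref{Thm-Ent} gives
\begin{equation}\label{twoent}
h_S=\Lambda_S,\qquad h_{S^+}>\Lambda_S .
\end{equation}

\subsection{Two systems of weights}
Let $M=\F_S$, and let $M^+=\PP(T^*M)$ be its projectivized cotangent bundle. The trace form identifies $T_x^*M$ with the nilradical of the Lie algebra of the stabilizer of $x$. This embeds $M^+$ equivariantly in $M\times\PP(\mathfrak g)$. By (F1), the only invariant measure on $M^+$ is the law of $\xi^+=(\xi_S,\xi_1\otimes\xi_{d-1}^\perp)$. Clearly $I(g_1;\xi^+)=h_{S^+}$.

Let $(p_g)_{g\in\supp\mu}$ be smooth positive functions on $M$ with sum $1$. For a word $w=(g_1,\dots,g_n)$, acting as $g_1\cdots g_n$, write $\mu(w)=\prod_j\mu(g_j)$ and
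\[
p_w(x)=\prod_{j=1}^np_{g_j}\big((g_1\cdots g_{j-1})^{-1}x\big),\qquad
\Theta_w(x)=\frac{\mu(w)}{J_w(x)\,p_w(wx)} .
\]
Then $\sum_wp_w=1$. For a random word, $\log\Theta_w(x)$ is a sum of $n$ values of a continuous function of the step and the state, along the Markov chain started at $x$. The stationary mean of this function is
\[
\Lambda_S-\E\log\big(p_{g_1}(\xi_S)/\mu(g_1)\big).
\]
It can be made arbitrarily close to $\Lambda_S-h_S=0$. To do so, mix the conditional probabilities $\PP(g_1=g\mid\xi_S=x)$ with a small multiple of the uniform law, and approximate the result in $L^1(\nu_S)$ by smooth functions with the same lower bound.

Define $p^+_w$ and $\Theta^+_w$ on $M^+$ in the same way, keeping the Jacobian $J_w$ \emph{of $M$}. The stationary mean can now be made close to $\Lambda_S-h_{S^+}$, which is negative by \eqref{twoent}.

If such a sum $S_n$ has stationary mean less than $t$, then $\sup_x\PP_x(S_n>tn)$ decays exponentially. Indeed, uniqueness of the invariant measure gives $n_0$ with $\sup_x\E_xS_{n_0}<tn_0$. Then $\sup_x\E_xe^{s(S_{n_0}-tn_0)}<1$ for small $s>0$, and the Markov property applies. We can thus choose first $(p_g^+)$ and $c_2>0$, and then $(p_g)$ and $c_3>0$, such that for large $n$,
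\begin{equation}\label{LD}
\sup_{z\in M^+}\PP\big(\Theta_w^+(z)>e^{-4c_2n}\big)\leq e^{-4c_2n},\qquad
\sup_{x\in M}\PP\big(\Theta_w(x)>e^{c_2n}\big)\leq e^{-c_3n}.
\end{equation}

\subsection{Damping of high frequencies}
Let $U_w\varphi=(\varphi J_w^{-1/2})\circ w^{-1}$, a unitary operator on $L^2(M)$. Then $\LL^n=\sum_w\mu(w)U_wJ_w^{-1/2}$. Choose smooth functions $0\leq\psi_w\leq1$ on $M$, equal to $1$ where $\Theta_w\leq e^{c_2n}$ and to $0$ where $\Theta_w\geq2e^{c_2n}$. Split
\[
\LL^n=T+T',\qquad T=\sum_wU_wa_w,\qquad a_w=\mu(w)\psi_wJ_w^{-1/2}.
\]
By \eqref{LD},
\begin{equation}\label{easy}
\|T\|_{1\to1}\leq1,\qquad\|T'\|_{1\to1}\leq e^{-c_3n},\qquad\|T'\|_{2\to2}\leq e^{Cn}.
\end{equation}

\begin{lemma}\label{Lem-Ess}
For large $n$, the norm of $T$ on $L^2(M)$ modulo compact operators satisfies $\|T\|_{\rm ess}\leq e^{-c_2n}$.
\end{lemma}

\begin{proof}
We use classical pseudodifferential operators of order zero \cite{See65}. The principal symbol is a $*$-homomorphism onto the smooth functions on the cosphere bundle. It is equivariant under diffeomorphisms, and the essential norm of an operator is the supremum of the modulus of its symbol.

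Regard functions on $M$ as functions on $M^+$, and put $r_w=(p_w+p_w^+)/2$, so that $\sum_wr_w=1$. Let $B_w$ and $C_w$ have symbols $\sqrt{r_w}$ and $a_w/\sqrt{r_w\circ w}$. The operator $U_w^{-1}B_wU_wC_w$ has symbol $a_w$. So $T=\sum_wB_wU_wC_w$ modulo compact operators. The Cauchy--Schwarz inequality in the Calkin algebra gives
\begin{align*}
\|T\|_{\rm ess}^2&\leq\Big\|\sum_wB_wB_w^*\Big\|_{\rm ess}\Big\|\sum_wC_w^*C_w\Big\|_{\rm ess}
=\sup_{z\in M^+}\sum_w\frac{a_w(z)^2}{r_w(wz)}\\
&\leq2\sup_{z\in M^+}\sum_w\mu(w)\psi_w(z)^2\min\{\Theta_w(z),\Theta_w^+(z)\}.
\end{align*}
We use $\Theta^+_w$ when it is at most $e^{-4c_2n}$, and $\Theta_w$ otherwise. By \eqref{LD}, the right side is at most $2e^{-4c_2n}+4e^{-3c_2n}$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm-AC}}
Let $(Q_t)$ be the heat semigroup of $M$. Each $Q_t$ maps $L^1$ continuously into $C^1$. Also $\|1-Q_t\|_{1\to1}\leq2$ and $\|1-Q_t\|_{2\to2}\leq1$. For a compact operator $T_0$ on $L^2$, we have $\|T_0(1-Q_t)\|\to0$ as $t\to0$. So by Lemma \ref{Lem-Ess} there is $t=t(n)>0$ with $\|T(1-Q_t)\|_{2\to2}\leq2e^{-c_2n}$.

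With $C$ as in \eqref{easy}, fix $\theta\in(0,1)$ such that $C\theta<c_3(1-\theta)$, and let $1/q=1-\theta/2$. The Riesz--Thorin theorem gives
\[
\|T'+T(1-Q_t)\|_{q\to q}\leq e^{(C\theta-c_3(1-\theta))n}+2e^{-c_2\theta n}.
\]
Fix $n$ so that the right side is at most $1/2$. The remaining part $TQ_t$ of $\LL^n$ is compact on $L^q$ and bounded from $L^1$ to $L^q$. Hence $\LL$ has essential spectral radius less than $1$ on $L^q$, and
\[
\|\LL^n\varphi\|_q\leq\tfrac12\|\varphi\|_q+C\|\varphi\|_1 .
\]
Since $\LL$ is a contraction of $L^1$, its powers are bounded on $L^q$.

By (F1), $(\LL^m\varphi)\,dx$ converges weakly to $(\int\varphi\,dx)\,\nu_S$. Taking $\varphi=1$ shows that $\nu_S$ has a density $\varrho\in L^q$. The same convergence shows that every eigenfunction with an eigenvalue of modulus one is a multiple of $\varrho$. Together with quasi-compactness and boundedness of the powers, this proves \eqref{gap}.

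Finally, $\LL^{m+1}1-\LL^m1$ has norm $O(e^{-cm})$ in $L^q$ and $O(e^{Cm})$ in $W^{1,q}$. By interpolation, these differences are summable in $W^{s,q}$ for small $s>0$. Thus $\varrho\in W^{s,q}$. \qed

\subsection{Proofs of the corollaries}
Corollary \ref{Cor-Coef} is Theorem \ref{Thm-AC} read in the affine chart $\{f_d\neq0\}$, whose complement is $\nu$-negligible by (F3).

For Corollary \ref{Cor-Ex}, observe that by Theorem \ref{Thm-Ent} the condition $h>d\lambda_1$ is equivalent to
\begin{equation}\label{open}
h_{\{1,d-1\}}>d\lambda_1 .
\end{equation}
The invariant measure depends continuously on the parameters, by uniqueness. So the left side of \eqref{open}, being a mutual information, is lower semicontinuous. The exponent $\lambda_1=\inf_nn^{-1}\E\log\|G_n\|$ is upper semicontinuous. Hence \eqref{open} is an open condition.

By Furstenberg's discretization theorem \cite{Fur71}, a lattice carries a fully supported probability measure $\mu_\infty$ with $\int\log\|g\|\,d\mu_\infty<\infty$, whose invariant measure on $\F$ is $dx$. The Lyapunov spectrum is simple and the invariant measure is unique also under this moment condition \cite{BQ16}. For $\mu_\infty$, the derivatives defining $h_S$ are Jacobians, so $h_{\{1,d-1\}}=\Lambda_{\{1,d-1\}}>d\lambda_1$. The same two semicontinuity properties hold along the normalized restrictions of $\mu_\infty$ to an exhausting sequence of finite sets. These restrictions eventually satisfy {\bf A2} and \eqref{open}. \qed

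\end{document}
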